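# The simplicial volume of manifolds covered by $\mathbb H^2\times\mathbb H^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed manifold $X$ locally isometric to $\mathbb H^2\times\mathbb H^3$ has simplicial volume $2\operatorname{vol}X/(\pi W)$, where $W=0.9427\ldots$ is the volume of the Weeks manifold. We also prove that $\|\Sigma\times N\|=(2v_3/W)\|\Sigma\|\|N\|$ for every closed oriented surface $\Sigma$ and every closed oriented $3$-manifold $N$, where $v_3$ is the volume of the regular ideal tetrahedron. Both results come from a sharp inequality for the volumes of the ideal tetrahedra spanned by six points. Equality is attained by a configuration defined over the cubic field of discriminant $-23$.

## 1. Introduction

Extremal properties of ideal simplices turn hyperbolic volume into a topological invariant. The invariant in question is the *simplicial volume* $\|X\|$ of a closed oriented manifold $X$: the infimum of $\sum|a_i|$ over the real singular cycles $\sum a_i\sigma_i$ representing the fundamental class [Gro].

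The simplest example is a hyperbolic surface $\Sigma$. The largest triangles are the ideal ones, of area $\pi$, and $\|\Sigma\|=\operatorname{area}\Sigma/\pi$. In $\mathbb H^n$, the largest simplex is the regular ideal one [Mil], [HaM]. If $v_n$ denotes its volume, then $\|X\|=\operatorname{vol}X/v_n$ for every closed hyperbolic $n$-manifold [Gro], [Thu]. Seidel's conjectures [Sei], treated in dimension $3$ by Cussy and Grossi [CuG], seek an algebraic description of the volume of a single ideal simplex. Here we solve an extremal problem that involves several ideal tetrahedra at once.

The problem comes from the proportionality principle: the ratio $\operatorname{vol}X/\|X\|$ depends only on the Riemannian universal cover of $X$. For a symmetric space of noncompact type, this ratio is the Gromov norm of the volume class [Buc2]. As far as we know, it has been determined only for the spaces $\mathbb H^n$ and, by Bucher [Buc1], for $\mathbb H^2\times\mathbb H^2$. Her theorem gives $\|\Sigma\times\Sigma'\|=\frac32\|\Sigma\|\|\Sigma'\|$ for surfaces; see [HeL] for an extension to $2$-dimensional homology classes. For a surface and a $3$-manifold, the estimates in [Buc3] and [Gro] place the corresponding factor between $\frac53$ and $10$.

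We prove in Theorem 6.2 that every closed oriented manifold locally isometric to $\mathbb H^2\times\mathbb H^3$ satisfies
$$\|X\|=\frac{2\operatorname{vol}X}{\pi W},\qquad W=0.94270736\ldots\tag{1.1}$$
The number $W$ is the volume of the Weeks manifold, the smallest closed orientable hyperbolic $3$-manifold [GMM]. In Theorem 6.3 we prove that
$$\|\Sigma\times N\|=\frac{2v_3}W\,\|\Sigma\|\,\|N\|,\qquad\frac{2v_3}W=2.15324\ldots,\tag{1.2}$$
for all closed oriented connected $\Sigma$ and $N$ of dimensions $2$ and $3$. A product with a circle has zero simplicial volume. So (1.2) and Bucher's formula determine the simplicial volume of every nontrivial product of closed manifolds of total dimension at most $5$.

Two ideas are taken from [Buc1]. The first is to represent the volume class by the alternated cup product $\Theta$ of the volume cocycles of the factors. The second is to test $\Theta$ on a simplex whose faces cancel because of orientation-reversing symmetries. In $\mathbb H^2\times\mathbb H^2$ the cocycle $\Theta$ itself has the least possible norm. Here we first correct it by a coboundary (Section 4). The correction rests on an inequality for five ideal points (Section 3), proved by means of the concavity of volume in the dihedral angles [Riv]. The simplex showing that the resulting bound is sharp is constructed in Section 5.

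## 2. Preliminaries

**2.1. Ideal tetrahedra.** Let $\mathbb C_+$ be the open upper half-plane. For $z\in\mathbb C_+$, the triangle with vertices $0,1,z$ has angles
$$\alpha(z):=\arg z,\qquad\beta(z):=-\arg(1-z),\qquad\gamma(z):=\pi-\alpha(z)-\beta(z).$$
These are the dihedral angles of the ideal tetrahedron with vertices $\infty,0,1,z$. Its volume is
$$D(z)=\text{Л}(\alpha)+\text{Л}(\beta)+\text{Л}(\gamma),\qquad\text{Л}(\theta):=-\int_0^\theta\log|2\sin x|\,dx,$$
see [Mil]. Putting $D(\bar z):=-D(z)$ and $D:=0$ on $\mathbb R$ gives the Bloch–Wigner function [Zag]. It satisfies $|D|\le v_3=1.0149416\ldots$, the identities $D(1-z)=D(1/z)=-D(z)$, and the five-term relation
$$D(u)+D(v)=D\Big(\frac u{1-v}\Big)+D\Big(\frac v{1-u}\Big)+D\Big(1-\frac{uv}{(1-u)(1-v)}\Big).\tag{2.1.1}$$

Put $I(\theta):=2\text{Л}(\theta/2)$ for $\theta\in[0,\pi]$. Then $I'(\theta)=-\log(2\sin\frac\theta2)$. So $I$ is concave, with maximum $I(\pi/3)=v_3$. The value $I(\pi/2)=0.9159\ldots$ is Catalan's constant.

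**2.1.2. Lemma.** *Let $z,z_0\in\mathbb C_+$.*

(a) $D(z)\le D(z_0)-\big(\alpha(z)-\alpha(z_0)\big)\log|1-z_0|-\big(\beta(z)-\beta(z_0)\big)\log|z_0|$.

(b) *$D(z)\le I(\theta)$ whenever $\theta$ is one of $\alpha(z),\beta(z),\gamma(z)$.*

(c) *If $y:=e^s/2<1$, then $I(\theta)+s\theta\le2y+\dfrac{y^3}{9(1-y^2)}$ for all $\theta\in[0,\pi]$.*

**Proof.** As a function of $(\alpha,\beta)$, the volume is concave: its Hessian has determinant $1$ and diagonal entry $-\cot\alpha-\cot\gamma<0$. By the law of sines, its partial derivatives are $-\log|1-z|$ and $-\log|z|$. This proves (a).

By concavity and symmetry, the largest volume with one angle equal to $\theta$ is $\text{Л}(\theta)+2\text{Л}(\frac{\pi-\theta}2)$. This equals $I(\theta)$ by the duplication formula for $\text{Л}$, which proves (b).

Finally,
$$I(\theta)+s\theta=\int_0^\theta\log\frac y{\sin(x/2)}\,dx\le\int_0^{2\arcsin y}\log\frac y{\sin(x/2)}\,dx=2\int_0^y\frac{\arcsin r}r\,dr,$$
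and $\arcsin r\le r+\frac{r^3}{6(1-y^2)}$ for $0\le r\le y$. This proves (c). ∎

The *cross-ratio* of four distinct points of $\mathbb{CP}^1$ is
$$[a,b,c,d]:=\frac{(a-d)(b-c)}{(a-c)(b-d)}.$$
If two of the points coincide, we set $[a,b,c,d]:=\frac12$. In all cases,
$$[b,c,d,a]=1-[a,b,c,d],\qquad[d,c,b,a]=[a,b,c,d].\tag{2.1.3}$$
For a suitable orientation of $\mathbb H^3$, the number $V(a,b,c,d):=D([a,b,c,d])$ is the signed volume of the ideal tetrahedron with these vertices.

**2.2. The Weeks tetrahedron.** Let $\tau=-0.877\ldots+0.744\ldots i$ be the root of $x^3+x^2-1$ in $\mathbb C_+$. The real root is $1/\rho$, where $\rho=1.3247179\ldots$ We have
$$1-\tau^3=\tau^2,\qquad1-\tau=\tau^5,\qquad|\tau|^2=\rho,\qquad\tau^3\in\mathbb C_+.$$
Define
$$\lambda:=\log\rho=0.2811995\ldots,\qquad W:=D(\tau^3)=0.9427073\ldots$$
Relation (2.1.1) with $u=v=\tau^3$ gives $D(\tau)=W/2$.

It is known that $W$ is the volume of the Weeks manifold and that $W=3\cdot23^{3/2}\zeta_K(2)/(4\pi^4)$ for $K:=\mathbb Q(\tau)$; see [NeY], [CFJR]. These identifications are not used in the proofs. In the coordinates of [CuG], the tetrahedron of shape $\tau^3$ is the one whose doubly stochastic Gram matrix has off-diagonal entries proportional to $1,\rho,\rho^{3/2}$.

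**2.2.1. Lemma.** *For $z\in\mathbb C_+$ and $\theta\in[0,\pi]$,*
$$D(z)\le W+\lambda\gamma(z)-\tfrac\lambda2\beta(z),\tag{2.2.2}$$
$$D(z)\le\tfrac W2+\tfrac\lambda2\big(4\pi-5\alpha(z)-\beta(z)\big),\tag{2.2.3}$$
$$I(\theta)-\lambda\theta<W-\tfrac{\pi\lambda}5,\qquad I(\theta)-2\lambda\theta<W-\tfrac{2\pi\lambda}5,\qquad I(\theta)+\lambda\theta<W+\tfrac{31\pi\lambda}{60}.\tag{2.2.4}$$

**Proof.** For $z_0=\tau^3$ we have $z_0^2=(1-z_0)^3$. Hence $2\alpha(z_0)+3\beta(z_0)$ is a multiple of $2\pi$ in $(0,3\pi)$, that is, it equals $2\pi$. Since $|1-z_0|=\rho$ and $|z_0|=\rho^{3/2}$, Lemma 2.1.2(a) gives (2.2.2).

For $z_0=\tau$ we have $z_0^5=1-z_0$ and $\alpha(z_0)>\pi/2$. Hence $5\alpha(z_0)+\beta(z_0)=4\pi$, and Lemma 2.1.2(a) gives (2.2.3).

By Lemma 2.1.2(c), the left sides in (2.2.4) are less than $0.762$, $0.573$, and $1.383$, respectively. The right sides exceed $0.766$, $0.589$, and $1.399$. ∎

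**2.3. Cocycles.** A *$k$-cochain* on a nonempty set $Z$ is an alternating function $Z^{k+1}\to\mathbb R$, and $\delta$ is the usual simplicial coboundary. The function $V$ is a cocycle on $\mathbb{CP}^1$. The cyclic orientation $\operatorname{or}\in\{0,\pm1\}$ of triples is a cocycle on $S^1$.

Let a group $\Gamma$ act on $Z$ and let $\varepsilon:\Gamma\to\{\pm1\}$ be a character, possibly trivial. A cochain $f$ is *equivariant* if $f\circ\eta=\varepsilon(\eta)f$ for all $\eta\in\Gamma$. An equivariant cocycle defines a class $[f]\in H^*(\Gamma;\mathbb R_\varepsilon)$. We use three standard facts; see [Gro], [Fri].

**(A)** Restricting an equivariant cocycle to a nonempty invariant subset does not change its class. In particular, signed volume of geodesic simplices defines the same class on $\mathbb H^n$ and on $\partial\mathbb H^n$. So $\pi\operatorname{or}$ and $V$ represent the volume classes of $\mathbb H^2$ and $\mathbb H^3$.

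**(B)** Suppose that the points of $Z$ have amenable stabilizers. Then every bounded equivariant cocycle on a $\Gamma$-set has the same class as some equivariant cocycle on $Z$ whose sup norm is no larger. (Integrate each variable against an equivariant family of means indexed by $Z$, and alternate.)

**(C)** For a connected CW complex $X$, the $\ell^1$-seminorm of $a\in H_k(X;\mathbb R)$ is the supremum of $\langle[f],a\rangle$ over the invariant cocycles $f$ on $\pi_1X$ with $\|f\|_\infty\le1$. In particular, a map inducing an isomorphism of fundamental groups preserves this seminorm.

## 3. Ideal pentagons

**3.1. Two tetrahedra with a common face.** Put $\theta_0:=2\pi/5$ and
$$\varphi(\theta):=\min\big\{\max\{\theta-\theta_0,0\},\ \pi/6\big\}.$$
Define $g,h:\mathbb C\to\mathbb R$ by
$$g(z):=\begin{cases}\frac\lambda2\big(\varphi(\alpha(z))-\varphi(\beta(z))\big),&z\in\mathbb C_+,\\0,&z\notin\mathbb C_+,\end{cases}\qquad h:=D-g.$$
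Then $|g|\le\pi\lambda/12<0.074$ and $g(1-\bar z)=-g(z)$. Outside $\mathbb C_+$ we have $h\le0$.

**3.1.1. Lemma.** *For $z\in\mathbb C_+$,*

(a) $h(z)\le W+\lambda\gamma(z)-\frac\lambda2\theta_0$;

(b) $h(z)\le I\big(\max\{\gamma(z),\pi/3\}\big)\le v_3$.

**Proof.** If $\beta\le\theta_0$, then $h\le D\le I(\gamma)$. This gives (b), and (a) follows from the first inequality in (2.2.4).

Let $\beta>\theta_0$. Then $h\le D+\frac\lambda2(\beta-\theta_0)$, and (a) follows from (2.2.2). The function $I(\beta)+\frac\lambda2(\beta-\theta_0)$ decreases on $[\theta_0,\pi]$ because $2\sin\frac\pi5>1.17>\sqrt\rho$. Hence $h\le I(\theta_0)\le v_3$, which is (b) for $\gamma\le\pi/3$.

If $\gamma>\pi/3$, keep $\gamma$ fixed and decrease $\beta$ to $\theta_0$. Along the way, $\frac{2\pi}5\le\beta<\frac{2\pi}3$ and $\alpha<\frac{4\pi}{15}$, so $\sin\beta/\sin\alpha>1.16>\sqrt\rho$. The derivative of $D+\frac\lambda2(\beta-\theta_0)$ with respect to $\beta$ is therefore $\frac\lambda2-\log\frac{\sin\beta}{\sin\alpha}<0$. At $\beta=\theta_0$ this function is at most $I(\gamma)$. ∎

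**3.1.2. Proposition.** *Let $u,v\in\mathbb C_+$ and $t:=1-\dfrac{uv}{(1-u)(1-v)}$. Then*
$$E:=h(u)+h(v)+2g(t)\le2W.$$

Note that equality holds for $u=v=t=\tau^3$.

**Proof.** Put $\psi:=\gamma(u)+\gamma(v)\in(0,2\pi)$. Since $\arg\frac z{1-z}=\pi-\gamma(z)$ on $\mathbb C_+$, we have $-\arg(1-t)\equiv\psi\pmod{2\pi}$.

*Case 1: $\psi\ge\pi$.* Then $t\notin\mathbb C_+$ and $g(t)=0$. The function $I(\max\{\theta,\pi/3\})$ is concave and nonincreasing. So Lemma 3.1.1(b) gives $E\le2I(\pi/2)<2W$.

In the remaining cases $\psi<\pi$. Hence $t\in\mathbb C_+$ and $\beta(t)=\psi$.

*Case 2: $\alpha(t)\le\theta_0$.* Here $2g(t)=-\lambda\varphi(\psi)$. If $\psi\le\theta_0+\pi/6$, then $\varphi(\psi)\ge\psi-\theta_0$, and Lemma 3.1.1(a) gives $E\le2W$. Otherwise, Lemma 3.1.1(b) gives
$$E\le2v_3-\pi\lambda/6<1.883<2W.$$

From now on $\alpha(t)>\theta_0$. Put $p:=\frac u{1-v}$ and $q:=\frac v{1-u}$. We have $1-p=t(1-u)$, so
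$$\arg p\equiv\alpha(u)+\beta(v),\qquad\arg(1-p)\equiv\alpha(t)-\beta(u)\pmod{2\pi}.\tag{3.1.3}$$
The right sides lie in $(0,2\pi)$ and $(-\pi,\pi)$, respectively. The same formulas hold for $q$ with $u$ and $v$ interchanged.

*Case 3: $p,q\in\mathbb C_+$.* By (3.1.3),
$$\alpha(p)+\alpha(q)=2\pi-\psi,\qquad\beta(p)=\beta(u)-\alpha(t),\qquad\beta(q)=\beta(v)-\alpha(t).$$
In particular, $\beta(u),\beta(v)>\theta_0$. Using (2.1.1), and then (2.2.3) for $p$ and $q$, we obtain
$$\begin{aligned}h(u)+h(v)&\le D(t)+D(p)+D(q)+\tfrac\lambda2\big(\beta(u)+\beta(v)-2\theta_0\big)\\&\le D(t)+W+\lambda\big(\tfrac52\psi+\alpha(t)-\pi-\theta_0\big).\end{aligned}$$
Since $\psi<\pi-\theta_0$, we have $\varphi(\psi)\ge\frac12(\psi-\theta_0)$. Hence
$$2g(t)\le\lambda\big(\alpha(t)-\theta_0\big)-\tfrac\lambda2(\psi-\theta_0).$$
Adding these estimates and using $\psi+\alpha(t)=\pi-\gamma(t)$ gives
$$E\le W+D(t)-2\lambda\gamma(t)+\tfrac{2\pi\lambda}5.$$
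This is less than $2W$ by Lemma 2.1.2(b) and the second inequality in (2.2.4).

*Case 4: one of $p,q$ is not in $\mathbb C_+$.* By symmetry, assume that $p\notin\mathbb C_+$. By (3.1.3), the possibly degenerate triangle $0,1,\bar p$ has angle $2\pi-\alpha(u)-\beta(v)$ at $0$ and angle $\alpha(t)-\beta(u)$ at $1$. Their sum is at most $\pi$, which means that $\alpha(t)\le\beta(v)-\gamma(u)$. Therefore
$$2g(t)\le\lambda\big(\beta(v)-\gamma(u)-\theta_0\big).$$
Bound $h(u)$ by Lemma 3.1.1(a), and $h(v)$ by $I(\beta(v))+\pi\lambda/12$. This gives
$$E\le W+I(\beta(v))+\lambda\beta(v)-\tfrac{31\pi\lambda}{60},$$
which is less than $2W$ by the third inequality in (2.2.4). ∎

**3.2. Reflections.** A *pentagon* is a tuple $F=(z_1,\dots,z_5)$ of points of $\mathbb{CP}^1$, not necessarily distinct, with indices modulo $5$. Put
$$x_j(F):=[z_{j+1},z_{j+2},z_{j+3},z_{j+4}],\qquad w_j(F):=D(x_j(F)).$$
The cocycle identity for $V$ reads $w_1+\dots+w_5=0$. If the points are distinct, the definition of cross-ratio gives $1-x_j=x_{j-1}x_{j+1}$.

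The *reflections* of $F$ are the pentagons $r_mF:=(z_{2m-1},z_{2m-2},\dots,z_{2m-5})$, $m=1,\dots,5$. By (2.1.3), $x_j(r_mF)=x_{2m-j}(F)$. We write $F^{\rm op}:=r_3F=(z_5,\dots,z_1)$. Define
$$L(F):=\tfrac15(2w_1+w_2-w_4-2w_5),\qquad P(F):=L(F)+g(x_2)-g(1-x_4).$$
Note that $L(F^{\rm op})=-L(F)$.

**3.2.1. Theorem.** *For every pentagon $F$ and every $m$, we have $P(F)+P(r_mF)\le2W$.*

**Proof.** Since $\sum w_j=0$, the sum $L(F)+L(r_mF)$ equals
$$w_1,\qquad-w_4-w_5,\qquad0,\qquad w_1+w_2,\qquad-w_5$$
for $m=1,2,3,4,5$, respectively. For $m=1,3,5$ it follows that $P(F)+P(r_mF)\le v_3+4\cdot0.074<2W$.

Let $m=2$. With $u:=1-x_4$ and $v:=1-x_5$, we have
$$P(F)+P(r_2F)=h(u)+h(v)+2g(x_2).$$
If $u$ or $v$ is not in $\mathbb C_+$, this is at most $v_3+2\cdot0.074<2W$.

Suppose that $u,v\in\mathbb C_+$. The only possible coincidence among the five points is then $z_4=z_5$. It would give $u=1-v$, which is impossible in $\mathbb C_+$. So the points are distinct, $x_3=\frac u{1-v}$, $x_1=\frac v{1-u}$, and $x_2=1-x_1x_3$. Proposition 3.1.2 applies with $t=x_2$.

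Finally, $g(1-\bar z)=-g(z)$ shows that $P$ is invariant under $F\mapsto\overline{F^{\rm op}}$. This involution conjugates $r_4$ to $r_2$, which settles the case $m=4$. ∎

## 4. Proof of the lower bound

**4.1. The corrected cocycle.** To treat $3$-manifolds that are not hyperbolic, we work in slightly greater generality. A *cross-ratio on a set $Z$* is a function $[-,-,-,-]:Z^4\to\mathbb C$ with the following property: for every $5$-tuple in $Z$ there is a $5$-tuple in $\mathbb{CP}^1$ such that all corresponding ordered quadruples have equal cross-ratios.

Then $V:=D\circ[-,-,-,-]$ is a cocycle on $Z$. The identities (2.1.3) and Theorem 3.2.1 hold in $Z$, since they involve at most five points.

For points $b_i=(\xi_i,z_i)\in S^1\times Z$, define the cocycle
$$\Theta(b_0,\dots,b_5):=\frac1{720}\sum_{\sigma\in S_6}\operatorname{sgn}\sigma\cdot\operatorname{or}(\xi_{\sigma0},\xi_{\sigma1},\xi_{\sigma2})\,V(z_{\sigma2},z_{\sigma3},z_{\sigma4},z_{\sigma5}).$$
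Write $F_i:=(z_{i+1},\dots,z_{i+5})$, with indices modulo $6$.

**4.1.1. Lemma.** *If $\xi_0,\dots,\xi_5$ are distinct and in positive cyclic order, then*
$$\Theta(b_0,\dots,b_5)=\frac1{12}\sum_{i=0}^5(-1)^iL(F_i).$$

**Proof.** If $\sigma0=0$ and $\sigma1=j$, then $\operatorname{sgn}\sigma\cdot V(z_{\sigma2},\dots,z_{\sigma5})=w_j(F_0)$. Each value $k$ of $\sigma2$ occurs six times, and $\sum_k\operatorname{or}(\xi_0,\xi_j,\xi_k)=6-2j$. So the permutations with $\sigma0=0$ contribute
$$\frac1{60}\sum_{j=1}^5(3-j)w_j(F_0)=\frac1{12}L(F_0).$$
The others are obtained by applying powers of the cyclic shift, which is an odd permutation. ∎

Let $U(F)$ be the maximum of $P$ over the five cyclic rotations of $F$, and put
$$Q(F):=\tfrac12\big(U(F^{\rm op})-U(F)\big).$$
Then $Q$ is invariant under rotations and $Q(F^{\rm op})=-Q(F)$. Every rotation of $F^{\rm op}$ is a reflection of every rotation of $F$. So Theorem 3.2.1 gives
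$$P(F)+Q(F)\le\tfrac12\big(U(F)+U(F^{\rm op})\big)\le W.\tag{4.1.2}$$

Define a $4$-cochain $B$ on $S^1\times Z$ as follows. It equals $\frac1{12}Q(z_1,\dots,z_5)$ when $\xi_1,\dots,\xi_5$ are distinct and in positive cyclic order, it is alternating, and it vanishes when two of the $\xi_i$ coincide. This is consistent because $5$-cycles are even.

**4.1.3. Theorem.** *If $\xi_0,\dots,\xi_5$ are distinct, then $|(\Theta+\delta B)(b_0,\dots,b_5)|\le W/2$.*

**Proof.** We may assume that the $\xi_i$ are in positive cyclic order. By Lemma 4.1.1,
$$12(\Theta+\delta B)=\sum_{i\text{ even}}(L+Q)(F_i)+\sum_{i\text{ odd}}(L+Q)(F_i^{\rm op}).$$
By (2.1.3),
$$x_2(F_i)=[z_{i+3},z_{i+4},z_{i+5},z_{i+1}]=1-x_4(F_{i+2}).$$
So the terms involving $g$ cancel in $P(F_0)+P(F_2)+P(F_4)$, and $L$ can be replaced by $P$ in the first sum. The same holds for the second sum, which is the first sum for the tuple $(z_5,\dots,z_0)$.

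Now (4.1.2) gives $12(\Theta+\delta B)\le6W$. A cyclic shift of the $b_i$ preserves the cyclic order and changes the sign of $\Theta+\delta B$. This gives the bound from below. ∎

**4.2. Manifolds.** Let $X$ be a closed oriented connected $5$-manifold with fundamental group $\Gamma$. Assume that $\Gamma$ acts on $S^1$ by orientation-preserving homeomorphisms and on $Z$ preserving a cross-ratio. Then $\operatorname{or}$ and $V$ define classes in $H^*(X;\mathbb R)$.

**4.2.1. Proposition.** $\big|\langle[\operatorname{or}]\cup[V],[X]\rangle\big|\le\frac W2\|X\|$.

**Proof.** The action of $\Gamma$ on $\widetilde X$ is free. So we can assign to each $p\in\widetilde X$, equivariantly, a point $z_p\in Z$ and a nonatomic probability measure $\nu_p$ on $S^1$.

Given a singular simplex with vertices $p_0,\dots,p_5$, average $\Theta+\delta B$ over the points $(\xi_i,z_{p_i})$, where the $\xi_i$ are independent with laws $\nu_{p_i}$. This defines a singular cocycle on $X$ representing $[\operatorname{or}]\cup[V]$. The $\xi_i$ are almost surely distinct, so its sup norm is at most $W/2$ by Theorem 4.1.3. ∎

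Let $N$ be a closed oriented connected $3$-manifold. By geometrization [BBBMP], $N$ can be cut along disjoint spheres and incompressible tori so that each piece, after its boundary spheres are capped with balls, is Seifert fibred or has hyperbolic interior of finite volume. If $M_1,\dots,M_k$ are these hyperbolic manifolds, then
$$v_3\|N\|=\operatorname{vol}M_1+\dots+\operatorname{vol}M_k\tag{4.2.2}$$
by [Gro], [Thu], [Som].

**4.2.3. Lemma.** *The set $\widetilde N$ carries a $\pi_1N$-invariant cross-ratio such that $\langle[V],[N]\rangle=v_3\|N\|$.*

**Proof.** The lifted spheres and tori divide $\widetilde N$ into closed *blocks*, arranged as a tree. Let $A$ be a block over $M_i$. Its stabilizer $\pi_1M_i$ acts on $\mathbb{CP}^1$ by the holonomy of the oriented hyperbolic structure.

Choose an equivariant map of sets $\pi_A:\widetilde N\to\mathbb{CP}^1$ that is constant on each component of $\widetilde N\setminus\operatorname{int}A$. A component bounded by a lifted torus is sent to the corresponding parabolic point. The group $\pi_1M_i$ acts freely on the other components and on $\operatorname{int}A$, so any equivariant choice will do there. Transport $\pi_A$ to the other blocks over $M_i$ by deck transformations. The resulting maps are well defined up to Möbius transformations.

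Suppose that $\pi_A$ takes at least four values on a given $5$-tuple, and let $A'\ne A$ be another hyperbolic block. At most two entries of the tuple lie in the component of $\widetilde N\setminus\operatorname{int}A$ containing $A'$. All the others lie in the component of $\widetilde N\setminus\operatorname{int}A'$ containing $A$. So $\pi_{A'}$ takes at most three values on the tuple.

We can therefore define the cross-ratio of four points of $\widetilde N$ as that of their images under the unique $\pi_A$ that keeps them distinct, and as $\frac12$ if there is no such $A$. By the previous paragraph, this is an invariant cross-ratio on $\widetilde N$.

Triangulate $N$ so that the spheres and tori are subcomplexes. On a simplex contained in a block $A$, every $\pi_{A'}$ with $A'\ne A$ is constant. So the Seifert pieces contribute nothing to $\langle[V],[N]\rangle$. The contribution of $M_i$ is the signed volume of a straightened relative fundamental cycle whose vertices on the boundary tori are sent to the cusps; the simplices added by coning off the boundary spheres are degenerate. This signed volume is $\operatorname{vol}M_i$ (see [Thu, Chapter 6] or [NeY]). It remains to apply (4.2.2). ∎

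**4.2.4. Corollary.** *The inequality $\ge$ holds in* (1.1) *and in* (1.2).

**Proof.** Both sides of (1.1) are multiplicative under finite covers. So we may assume that $\pi_1X\le\mathrm{PSL}_2\mathbb R\times\mathrm{PSL}_2\mathbb C$. Take $Z=\mathbb{CP}^1$. By (A), $\pi[\operatorname{or}]\cup[V]$ is the volume class up to sign, and Proposition 4.2.1 applies.

Both sides of (1.2) vanish if $\Sigma$ is a sphere or a torus. Otherwise, let $\pi_1\Sigma$ act on $S^1$ as a Fuchsian group. Then $|\langle[\operatorname{or}],[\Sigma]\rangle|=\operatorname{area}\Sigma/\pi=\|\Sigma\|$. Apply Proposition 4.2.1 with $Z=\widetilde N$ as in Lemma 4.2.3. ∎

## 5. An extremal hexagon

Put $Y:=\mathbb H^2\times\mathbb H^3$ and $G:=\mathrm{PGL}_2\mathbb R\times\mathrm{PGL}_2\mathbb C$. Let $\varepsilon:G\to\{\pm1\}$ be the sign of the determinant of the first component. It is the orientation character of the action of $G$ on $Y$. Let $\omega$ be the volume form of $Y$ and $[\omega]\in H^5(G;\mathbb R_\varepsilon)$ its class, with $G$ regarded as a discrete group. The cocycle $\Theta$ on $\mathbb{RP}^1\times\mathbb{CP}^1$ is equivariant, and $\pi[\Theta]=\pm[\omega]$ by (A).

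The field $K=\mathbb Q(\tau)$ has ring of integers $\mathbb Z[\tau]$. Its real embedding $\tau\mapsto1/\rho$ and its inclusion in $\mathbb C$ give embeddings
$$\mathbb P^1(K)\subset\mathbb{RP}^1\times\mathbb{CP}^1,\qquad\Lambda:=\mathrm{PGL}_2R\le G,\qquad\text{where }R:=\mathbb Z[\tau,\tfrac12].$$
Let $C_*$ be the real oriented chain complex of the full simplex on the orbit $\Lambda\infty\subset\mathbb P^1(K)$. Consider
$$H:=(z_0,\dots,z_5):=(\tau^{-3},\ \infty,\ -\tau,\ 0,\ \tau^2,\ 1)\in C_5.$$
Its five finite vertices differ pairwise by units, so they form an exceptional sequence in the sense of Lenstra [Len]. A reduction theory for $\mathrm{GL}_2$ over this field is described in [GuY].

**5.1. Lemma.** *The simplex $H$ is a cycle in $C_*\otimes_\Lambda\mathbb R_\varepsilon$, and $\Theta(H)=W/2$.*

**Proof.** The Möbius transformations
$$\mu_1(z):=\frac1{1-z},\qquad\mu_2(z):=\frac{\tau^2(z+\tau)}{z-\tau^2},\qquad\mu_3(z):=\frac{\tau^2}z$$
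have determinants $1$, $-\tau$, and $-\tau^2$, so they belong to $\Lambda$. Using $\tau^2(1+\tau)=1$, one checks that $\mu_1(z_i)=z_{i+2}$ and $\mu_2(z_i)=z_{5-i}$. Hence every face of $H$ is, up to sign, a $\Lambda$-translate of
$$F_0=(\infty,\ -\tau,\ 0,\ \tau^2,\ 1).$$
The map $\mu_3$ fixes $-\tau$, interchanges $\infty$ with $0$, and interchanges $\tau^2$ with $1$. This permutation is even, while $\varepsilon(\mu_3)=-1$. Therefore $F_0=-F_0=0$ in $C_4\otimes_\Lambda\mathbb R_\varepsilon$, and $H$ is a cycle.

In the real embedding, $z_2<z_3<z_4<z_5<z_0<z_1=\infty$. So Lemma 4.1.1 applies. The cross-ratios of $F_0$ are
$$(x_1,\dots,x_5)=(\tau,\tau^3,\tau,\tau^2,\tau^2).$$
Thus $(w_1,\dots,w_5)=(\frac W2,W,\frac W2,-W,-W)$ and $L(F_0)=W$. The symmetries $\mu_1$ and $\mu_2$ give $L(F_{i+2})=L(F_i)$ and $L(F_5)=L(F_0^{\rm op})=-W$. Hence $\Theta(H)=6W/12$. ∎

The Gromov norm allows unbounded coboundaries, so we need to know that $H$ comes from an ordinary homology class. This is the reason for inverting $2$.

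**5.2. Lemma.** *There exists $\zeta\in H_5(\Lambda;\mathbb R_\varepsilon)$ such that $\langle[f],\zeta\rangle=f(H)$ for every equivariant $5$-cocycle $f$ on $\Lambda\infty$.*

**Proof.** The complex $C_*$ is a resolution of $\mathbb R$. So there is a spectral sequence [Bro, Chapter VII]
$$E^1_{pq}=\bigoplus_\sigma H_q(\Lambda_\sigma;\mathbb R_\sigma)\ \Longrightarrow\ H_{p+q}(\Lambda;\mathbb R_\varepsilon).$$
Here $\sigma$ runs over the orbits of $p$-simplices, and $\mathbb R_\sigma$ is a sign representation of the stabilizer $\Lambda_\sigma$. By Lemma 5.1, $H$ defines an element of $E^2_{5,0}$. It suffices to show that this element survives, and we check that $E^1_{3,1}=E^1_{2,2}=E^1_{1,3}=E^1_{0,4}=0$.

For $p\ge2$ the stabilizers are finite. This settles the first two terms.

The polynomial $x^3+x^2-1$ is irreducible modulo $2$. So $R^\times$ is a finitely generated abelian group of rank $2$ by Dirichlet's unit theorem. The stabilizer of an edge has a subgroup of index at most $2$ that embeds in $R^\times$. Hence $E^1_{1,3}=0$.

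The stabilizer of $\infty$ is $R\rtimes R^\times$. The element $2\in R^\times$ acts on $H_j(R;\mathbb R_\varepsilon)=\bigwedge^j(R\otimes\mathbb R)\otimes\mathbb R_\varepsilon$ as multiplication by $2^j$. Since $R^\times$ is abelian, this element acts trivially on $H_*(R^\times;H_j(R;\mathbb R_\varepsilon))$. That homology therefore vanishes for $j>0$. Thus $E^1_{0,4}=H_4(R^\times;\mathbb R_\varepsilon)=0$. ∎

**5.3. Proposition.** *If $f$ is a bounded $G$-equivariant cocycle on $Y$ with $[f]=a[\omega]$, then $\|f\|_\infty\ge|a|\pi W/2$.*

**Proof.** The stabilizers of points of $\Lambda\infty$ are solvable. By (B), the restriction of $[f]$ to $\Lambda$ is represented by an equivariant cocycle $f'$ on $\Lambda\infty$ with $\|f'\|_\infty\le\|f\|_\infty$. By Lemmas 5.1 and 5.2,
$$|f'(H)|=|\langle[f],\zeta\rangle|=|a|\pi\,|\langle[\Theta],\zeta\rangle|=|a|\pi W/2.\qquad∎$$

## 6. Proof of the volume formulas

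Let $G_0:=\ker\varepsilon$. Given a bounded $5$-cocycle $f$ on a set $S$ and a smooth locally finite partition of unity $(\chi_s)_{s\in S}$ on a manifold, consider the closed form
$$\Omega:=\sum_{s_0,\dots,s_5}f(s_0,\dots,s_5)\,\chi_{s_0}\,d\chi_{s_1}\wedge\dots\wedge d\chi_{s_5}.$$
Suppose that the manifold is the universal cover of $X$, that $\pi_1X$ acts on $S$ preserving $f$, and that the partition is equivariant. Then $\Omega$ descends to $X$ and represents $[f]$.

The following averaging argument is the usual proof of the proportionality principle ([Gro], [Buc2]), arranged so as to allow cusps.

**6.1. Lemma.** *Let $\Gamma\le G_0$ be a torsion-free lattice acting on $S$ and preserving $f$. Let $(\chi_s)$ be an equivariant partition of unity on $Y$ as above, with $\sum_s|d\chi_s|$ bounded. Then*
$$\Big|\int_{\Gamma\backslash Y}\Omega\,\Big|\le\frac{2\operatorname{vol}(\Gamma\backslash Y)}{\pi W}\,\|f\|_\infty.$$

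**Proof.** Define straight simplices in $Y$ by normalized convex combinations in the hyperboloid model of each factor. For a $5$-form $\Psi$, let $J\Psi$ be the cochain on $Y$ obtained by integrating $\Psi$ over straight simplices. Then $J\omega$ represents $[\omega]$.

The partition of unity is a Lipschitz map $\chi$ from $Y$ to the simplex of finitely supported probability measures on $S$, with the $\ell^1$-metric. The form $\Omega$ is the pullback of a bounded closed form on this simplex. The integral of that form over the affine simplex with vertices $\chi(p_0),\dots,\chi(p_5)$ is
$$\hat f(p_0,\dots,p_5):=\sum_{s_0,\dots,s_5}f(s_0,\dots,s_5)\,\chi_{s_0}(p_0)\cdots\chi_{s_5}(p_5).$$
Clearly $\|\hat f\|_\infty\le\|f\|_\infty$.

Apply Stokes' theorem to the linear homotopy between the $\chi$-image of a straight simplex and the affine simplex with the same vertices. We obtain
$$\hat f-J\Omega=\delta b$$
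for a continuous $\Gamma$-invariant cochain $b$. Since $\chi$ is Lipschitz, $b$ is bounded on each $G_0$-orbit in $Y^5$. So we can average this identity over the invariant probability measure on $\Gamma\backslash G_0$. The average of $\Omega$ is $a\omega$, where
$$a:=\frac1{\operatorname{vol}(\Gamma\backslash Y)}\int_{\Gamma\backslash Y}\Omega.$$
Averaging also over $G/G_0$, with the sign $\varepsilon$, gives a $G$-equivariant cocycle of class $a[\omega]$ and norm at most $\|f\|_\infty$. It remains to apply Proposition 5.3. ∎

**6.2. Theorem.** *Every closed oriented manifold $X$ locally isometric to $\mathbb H^2\times\mathbb H^3$ satisfies*
$$\|X\|=\frac{2\operatorname{vol}X}{\pi W}.$$
*Equivalently, the volume class of $\mathbb H^2\times\mathbb H^3$ has Gromov norm $\pi W/2$.*

**Proof.** After passing to a finite cover, we have $X=\Gamma\backslash Y$ with $\Gamma\le G_0$. Take $S=\Gamma$ and a partition of unity formed by the translates of a compactly supported function. Lemma 6.1 and (C) give the inequality $\le$. The opposite inequality is Corollary 4.2.4. The reformulation in terms of the Gromov norm is [Buc2, Theorem 2]. ∎

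**6.3. Theorem.** *For every closed oriented connected surface $\Sigma$ and every closed oriented connected $3$-manifold $N$,*
$$\|\Sigma\times N\|=\frac{2v_3}W\,\|\Sigma\|\,\|N\|.$$

**Proof.** By Corollary 4.2.4, it remains to prove $\le$ when $\Sigma$ is hyperbolic.

The pinching map $N_1\#N_2\to N_1\vee N_2$ induces an isomorphism of fundamental groups. So (C) gives
$$\|\Sigma\times(N_1\#N_2)\|\le\|\Sigma\times N_1\|+\|\Sigma\times N_2\|.$$
Since $\|N\|$ is additive under connected sums, we may assume that $N$ is prime. Then $N$ splits along tori alone into Seifert and hyperbolic pieces.

Cover $N$ by finitely many open sets of three kinds: a collar of each torus, balls in the hyperbolic pieces, and fibred solid tori in the Seifert pieces. Choose a subordinate smooth partition of unity with two properties. First, the function of each collar equals $1$ near its torus. Second, on each Seifert piece all the functions are pulled back from the base orbifold.

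This partition lifts to an equivariant partition of unity on $\widetilde N$, indexed by the set $S_N$ of components of the preimages of the open sets. Multiply it by an equivariant partition of unity on $\mathbb H^2$ with compact supports, indexed by $\pi_1\Sigma$. We obtain a partition of unity on $\mathbb H^2\times\widetilde N$ indexed by $S:=\pi_1\Sigma\times S_N$.

The stabilizers of the points of $S$ in $\pi_1(\Sigma\times N)$ are abelian. By (B) and (C),
$$\|\Sigma\times N\|=\sup_f\int_{\Sigma\times N}\Omega,$$
where $f$ runs over the invariant cocycles on $S$ with $\|f\|_\infty\le1$.

Over a Seifert piece, every $d\chi_s$ vanishes in the direction of the fibres. So the top-degree form $\Omega$ vanishes there. On a hyperbolic piece $M_i$, the chosen functions are locally constant outside a compact set. So Lemma 6.1 applies to $\Sigma\times M_i$ with its complete metric. Summing over $i$ and using (4.2.2), we obtain
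$$\|\Sigma\times N\|\le\sum_i\frac{2\operatorname{area}\Sigma\cdot\operatorname{vol}M_i}{\pi W}=\frac{2v_3}W\,\|\Sigma\|\,\|N\|.\qquad∎$$

The next statement was proved in [Buc3] for total spaces of dimension at most $4$.

**6.4. Corollary.** *If $X$ is an oriented bundle over $N$ with fibre $\Sigma$, then $\|X\|\ge\|\Sigma\times N\|$.*

**Proof.** We may assume that $\Sigma$ is hyperbolic. Conjugation on the normal subgroup $\pi_1\Sigma$ gives an orientation-preserving action of $\pi_1X$ on $S^1=\partial\pi_1\Sigma$ that extends the Fuchsian action. Take $Z=\widetilde N$ as in Lemma 4.2.3. Integration over the fibre gives
$$\big|\langle[\operatorname{or}]\cup[V],[X]\rangle\big|=\|\Sigma\|\cdot v_3\|N\|.$$
It remains to apply Proposition 4.2.1 and Theorem 6.3. ∎
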